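\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\diff}{\,\mathrm d}

\begin{document}

\title{Sharp dilation inequalities for symmetric convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A40; Secondary: 60E15, 52A20, 28C20.}
\keywords{S-inequality, concavity principles, rotationally invariant measures, log-concave measures, small ball probabilities.}

\begin{abstract}
We prove the S-inequality for every rotationally invariant probability measure on $\R^n$ or $\C^n$ whose density is nonincreasing and log-concave in the logarithm of the radius. This settles the conjecture that bands have the smallest convex hull among symmetric subsets of the sphere of given area, as well as the complex Gaussian S-conjecture. The proof applies a concavity principle for marginals to the cones over the facets of an extremal polyhedron. It also gives the sharp form of Borell's lemma for even log-concave measures. Finally, we use the $L_2$ method to find the optimal exponent in the Gaussian small ball estimate of Lata\l a and Oleszkiewicz.
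\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dilates of symmetric convex sets}

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. The \emph{S-inequality} of Lata\l a and Oleszkiewicz \cite{LO99} states that if $K$ is a symmetric convex set and $P$ is a symmetric strip with $\gamma_n(K)=\gamma_n(P)$, then
\begin{equation}\label{eq:S}
\forall\ t\ge1,\qquad \gamma_n(tK)\ge\gamma_n(tP).
\end{equation}
The question goes back to Shepp and appeared in print in \cite{Sza91}. It had been answered for $n\le3$ by Sudakov and Zalgaller \cite{SZ74} and for unconditional sets by Kwapie\'n and Sawa \cite{KS93}. The proof in \cite{LO99} passes to the plane by Ehrhard symmetrization and ends with delicate one-dimensional estimates, which tie it to the real Gaussian measure.

The other basic fact about dilates is the B-inequality \cite{CFM04}, that is, the log-concavity of $s\mapsto\gamma_n(e^sK)$; see \cite[Appendix]{CE25} for an earlier proof by Brascamp and Lieb. Cordero-Erausquin and Rotem \cite{CR23} extended it to all measures with density $e^{-w(|x|)}$, where
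\begin{equation}\label{eq:w}
w:[0,\infty)\to(-\infty,\infty]\text{ is nondecreasing and }s\mapsto w(e^s)\text{ is convex}.
\end{equation}
Cordero-Erausquin and Eskenazis \cite{CE25} then showed that, for these weights, the B-inequality and the dimensional Brunn--Minkowski inequality both come from \emph{concavity principles for marginals}. Here we study \eqref{eq:S} for the same weights.

We treat real and complex spaces together. Throughout, $\K$ is $\R$ or $\C$, $n\ge2$, and
\[
k=\dim_\R\K,\qquad N=kn,\qquad d=N-k.
\]
A set, function or measure on $\K^n$ is called \emph{symmetric} if it is invariant under multiplication by scalars of modulus one. We write $B$ and $S$ for the Euclidean unit ball and sphere, $|\cdot|$ for volume and $\cH$ for $(N-1)$-dimensional Hausdorff measure. The set $P_p=\{z\in\K^n:|z_1|\le p\}$ is a strip if $\K=\R$ and a cylinder if $\K=\C$.

\subsection{The S-inequality for rotationally invariant measures}

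Two extensions of \eqref{eq:S} have been conjectured. In his ICM survey \cite{Lat02}, Lata\l a proposed replacing $\gamma_n$ by a rotationally invariant measure with monotone density. He isolated the geometric statement behind this problem: among symmetric subsets of the sphere of given area, a band has the convex hull of least volume. This was known for $n\le3$ by \cite{SZ74}.

The second conjecture, due to Pe\l czy\'nski and studied by Tkocz \cite{Tko11}, is that cylinders are extremal for the Gaussian measure on $\C^n$. Tkocz proved it as long as the measures involved stay below a constant $c>0.64$, and Nayar and Tkocz \cite{NT13} proved it for complete Reinhardt sets. Our main result addresses both problems.

\begin{theorem}\label{thm:main}
Let $\mu$ be a probability measure on $\K^n$ with density $e^{-w(|z|)}$, where $w$ satisfies \eqref{eq:w}. If $K$ is a symmetric convex set and $\mu(K)\ge\mu(P_p)$ for some $p>0$, then
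\begin{equation}
\forall\ t\ge1,\qquad \mu(tK)\ge\mu(tP_p).
\end{equation}
\end{theorem}

The theorem covers all rotationally invariant log-concave measures, and heavy-tailed densities such as $(1+|z|^2)^{-\alpha}$ with $\alpha>N/2$. Monotonicity of the density alone is not enough, even in $\R^2$; see Section~\ref{sec:last}. For the standard Gaussian measure $\gamma$ on $\C^n$ we obtain the complex S-conjecture in full:
\begin{equation}
\forall\ t\ge1,\qquad 1-\gamma(tK)\le\big(1-\gamma(K)\big)^{t^2}.
\end{equation}
The case of the uniform measure on $B$ gives the convex hull conjecture in every dimension.

\begin{corollary}\label{cor:hull}
Let $A\subseteq S$ be a symmetric Borel set with $\cH(A)\ge\cH(P_p\cap S)$. Then
\[
|\mathrm{conv}(A)|\ge|P_p\cap B|=|\mathrm{conv}(P_p\cap S)|.
\]
\end{corollary}

\subsection{Dilation inequalities for $\beta$-concave functions}

Let $G$ be the distribution function of a positive random variable. We say that a probability measure $\mu$ on $\K^n$ \emph{dominates} $G$ if, for every symmetric convex set $K$, every $p>0$ and every $t\ge1$,
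\begin{equation}\label{eq:dom}
\mu(K)\ge G(p)\quad\Longrightarrow\quad\mu(tK)\ge G(tp).
\end{equation}
Thus Theorem~\ref{thm:main} says that $\mu$ dominates $G(p)=\mu(P_p)$. Without rotational invariance, the same method gives the following.

\begin{theorem}\label{thm:beta}
Let $\beta>0$, let $C\subseteq\K^n$ be a symmetric convex set and let $\Phi:C\to\R_+$ be a symmetric concave function such that $\diff\mu=\Phi^\beta\mathbf 1_C\diff z$ is a probability measure. Then $\mu$ dominates the distribution with density proportional to $s^{k-1}(1-s)_+^{\beta+d}$ on $(0,\infty)$. Moreover, every probability measure on $\K^n$ with a symmetric log-concave density dominates the distribution with density $s^{k-1}e^{-s}$.
\end{theorem}

Both statements are sharp. Equality holds in \eqref{eq:dom} for $K=P_p$ and densities proportional to $(1-|z_1|-|z'|)_+^\beta$ and $e^{-|z_1|-|z'|}$, where $z=(z_1,z')$. For even log-concave measures on $\R^n$ the conclusion reads
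\begin{equation}\label{eq:borell}
\forall\ t\ge1,\qquad 1-\mu(tK)\le\big(1-\mu(K)\big)^t.
\end{equation}
The refinement of Borell's lemma \cite{Bor74} obtained by localization \cite{LS93,Gue99,Fra09} has the exponent $(t+1)/2$, which is optimal when $\mu$ is not assumed even. Nayar and Tkocz \cite{NT13} proved \eqref{eq:borell} for the product exponential measure and unconditional sets; see also \cite{NT14}.

\begin{corollary}\label{cor:app}
Let $\mu$ be a measure from Theorem~\ref{thm:main} or Theorem~\ref{thm:beta} and let $G$ be the corresponding distribution function. Let $X$ have law $\mu$ and let $\xi$ have distribution function $G$.
\begin{enumerate}
\item[(i)] For every seminorm on $\K^n$ and all $0<a<b$ with $\E\xi^b<\infty$,
\[
\big(\E\|X\|^b\big)^{1/b}\le\frac{(\E\xi^b)^{1/b}}{(\E\xi^a)^{1/a}}\big(\E\|X\|^a\big)^{1/a}.
\]
\item[(ii)] If $K,L$ are symmetric convex sets with $\mu(K)\ge G(p_1)$ and $\mu(L)\ge G(p_2)$, where $p_1,p_2>0$, then $\mu(K+L)\ge G(p_1+p_2)$.
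\end{enumerate}
\end{corollary}

In particular, the best Kahane--Khinchine constant is $\Gamma(1+b/2)^{1/b}/\Gamma(1+a/2)^{1/a}$ for complex Gaussian vectors and $\Gamma(1+b)^{1/b}/\Gamma(1+a)^{1/a}$ for even log-concave vectors in $\R^n$. For even log-concave $\mu$, part (ii) says that $1-\mu(K+L)\le(1-\mu(K))(1-\mu(L))$.

\subsection{Small ball estimates in terms of the inradius}

For $t<1$, the comparison with a strip can be much improved when $K$ contains a large ball. Lata\l a and Oleszkiewicz \cite{LO05} proved that if $rB\subseteq K$ and $\gamma_n(K)\le1/2$, then $\gamma_n(tK)\le(2t)^{r^2/4}\gamma_n(K)$. They raised the problem of proving a bound $(C_\kappa t)^{\kappa r^2}$ for every $\kappa<1$ and all large $r$. Our last result does this.

\begin{theorem}\label{thm:small}
Let $\kappa\in(0,1)$ and $r>500(1-\kappa)^{-3}$. If $K\subseteq\R^n$ is a symmetric convex set with $rB\subseteq K$ and $\gamma_n(K)\le1/2$, then
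\begin{equation}\label{eq:small}
\forall\ t\in(0,1],\qquad \gamma_n(tK)\le\Big(t^\kappa e^{(1-t^2)/2}\Big)^{r^2}\gamma_n(K).
\end{equation}
\end{theorem}

The ball of Gaussian measure $1/2$ has $r^2=n+o(n)$ and $\gamma_n(tK)=(te^{(1-t^2)/2})^{n+o(n)}$. So, as $r\to\infty$, the theorem gives the exact exponential rate for each fixed $t$.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the tools and explains how they are used. In Section~\ref{sec:formula} we express the measure of the dilates of a polyhedron through marginals. Theorem~\ref{thm:main} and Corollary~\ref{cor:hull} are proved in Section~\ref{sec:cross}, Theorem~\ref{thm:beta} and Corollary~\ref{cor:app} in Section~\ref{sec:beta}, and Theorem~\ref{thm:small} in Section~\ref{sec:small}. Section~\ref{sec:last} contains a counterexample and some questions.

\subsection*{Related work}
A proof of the log-Brunn--Minkowski conjecture, and with it of the B-inequality for all even log-concave measures, was announced in \cite{OAI26}. We do not use it. The deficit in the Gaussian B-inequality was related to the inradius in \cite{HLRV}, and Dirichlet-type estimates were combined with the $L_2$ method in \cite{Liv24}. These are the closest antecedents of Proposition~\ref{prop:deficit} known to us.

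\section{Concavity principles and the $L_2$ method}\label{sec:prelim}

\subsection{Concavity of marginals}

We use the following theorem of Borell \cite{Bor75} and Brascamp and Lieb \cite{BL76}.

\begin{theorem}\label{thm:BBL}
Let $\Omega\subseteq\R\times\R^d$ be convex, with sections $\Omega_s=\{y:(s,y)\in\Omega\}$, let $\Psi:\Omega\to\R_+$ be concave and let $\beta>0$. Provided that the integrals are finite, the function
\[
s\longmapsto\Big(\int_{\Omega_s}\Psi(s,y)^\beta\diff y\Big)^{\frac1{\beta+d}}
\]
is concave on the interval where it is positive.
\end{theorem}

By \cite[Theorem~1]{CE25}, one may replace $\diff y$ by $e^{-w(|y|)}\diff y$, with $w$ as in \eqref{eq:w}, when the sections are symmetric and $\Psi$ is even in $y$. In particular (see \cite[Corollary~2]{CE25} or \cite{CR23}), the measures of Theorem~\ref{thm:main} satisfy
\begin{equation}\label{eq:quasi}
\forall\ \lambda\in(0,1),\qquad\mu\big(\lambda K+(1-\lambda)L\big)\ge\min\{\mu(K),\mu(L)\}
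\end{equation}
for symmetric convex sets $K,L$. The measures of Theorem~\ref{thm:beta} satisfy \eqref{eq:quasi} because they are log-concave.

\subsection{The $L_2$ method}

Let $K\subset\R^n$ be a convex body with smooth boundary and outer unit normal $\nu$. Write $\E_K$ for expectation with respect to the normalized restriction of $\gamma_n$ to $K$, and set $\mathcal Lu=\Delta u-\langle x,\nabla u\rangle$. If $f$ is smooth and $\E_Kf=0$, the problem $\mathcal Lu=f$, $\partial_\nu u=0$ has a solution which is smooth up to the boundary and unique up to a constant. Since $K$ is convex, the weighted Reilly formula (see \cite{KM18} or \cite[Section~2.1]{CE25}) gives
\begin{equation}\label{eq:reilly}
\E_K(\mathcal Lu)^2\ge\E_K\big(\|\nabla^2u\|_\HS^2+|\nabla u|^2\big).
\end{equation}
We also use the Poincar\'e inequality $\mathrm{Var}_K(f)\le\E_K|\nabla f|^2$ of \cite{BL76}, and the logarithmic Sobolev inequality $\mathrm{Ent}_{\gamma_n}(g^2)\le2\int|\nabla g|^2\diff\gamma_n$ of \cite{Gro75}.

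\subsection{Our contribution}

We use two ideas. The first is to study a weighted measure through marginals in which the section and the integrand move together, keeping the dimensional exponent; such marginals also appear in \cite{CE25}. For dilates of a polyhedron, the natural sections are its facets. These are not symmetric, so the weighted principle does not apply to them. However, the weights $(1-|z|^2)_+^{\beta/2}$ can be absorbed into the concave function, and then Theorem~\ref{thm:BBL} suffices. All other weights satisfying \eqref{eq:w} reduce to these.

The resulting inequalities cannot be summed over the facets of a general polyhedron. The new step is to pass to an \emph{extremal} polyhedron, whose first-order conditions make all facets behave alike. Optimizing over support numbers goes back to Minkowski, and bounding a profile by examining its minimizers is familiar from isoperimetry \cite{BP86}. The comparison of the inradius with the width of the strip already appears in \cite{LO99}.

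The second idea, taken from \cite{CE25}, is to combine the functional and the geometric form of the $L_2$ method. For dilations, the solutions of the two corresponding Neumann problems differ by $|x|^2/2$. The functional one gives the B-inequality with a remainder. The boundary values of the geometric one force that remainder to be large, and this leads to Theorem~\ref{thm:small}.

\section{A formula for the measure of dilates}\label{sec:formula}

Call a probability measure $\mu$ on $\K^n$ \emph{regular} if it has a continuous, compactly supported, symmetric density $\varrho$ such that $s\mapsto\varrho(sz)$ is nonincreasing on $[0,\infty)$ for every $z$. Let $\langle\cdot,\cdot\rangle$ be the standard inner product, $\K$-linear in the first variable. For a unit vector $\theta$, the space $\theta^\perp$ has real dimension $d$. Given a closed convex set $F\subseteq\theta^\perp$, define the \emph{conical marginal}
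\begin{equation}
\phi_{\theta,F}(s)=\int_{sF}\varrho(s\theta+y)\diff y=s^d\int_F\varrho\big(s(\theta+y)\big)\diff y,\qquad s>0.
\end{equation}
The second expression shows that
\begin{equation}\label{eq:vanish}
\phi_{\theta,F}(s)=0\quad\Longrightarrow\quad\phi_{\theta,F}\equiv0\text{ on }[s,\infty).
\end{equation}
Let $c_1=2$ and $c_2=2\pi$, so that $\int_\K g(|\zeta|)\diff\zeta=c_k\int_0^\infty s^{k-1}g(s)\diff s$.

Fix unit vectors $\theta_1,\dots,\theta_M$, no two of which are proportional over $\K$. For $h\in[0,\infty)^M$ put
\[
K_h=\big\{z\in\K^n:\ |\langle z,\theta_j\rangle|\le h_j\text{ for all }j\big\}.
\]
We call $K_h$ a polyhedron in the complex case too. When all $h_j$ are positive, let $\phi_j=\phi_{\theta_j,F_j}$, where
\[
F_j=\big\{y\in\theta_j^\perp:\ |\langle\theta_j+y,\theta_i\rangle|\le h_i/h_j\text{ for all }i\ne j\big\}.
\]
The sets $F_j$ do not change when $h$ is multiplied by a positive number.

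\begin{lemma}\label{lem:formula}
Let $\mu$ be regular and $h\in(0,\infty)^M$. For $0<a<b\le\infty$, with the convention $\infty K_h=\K^n$,
\begin{equation}\label{eq:cones}
\mu(bK_h)-\mu(aK_h)=c_k\sum_{j=1}^Mh_j^k\int_a^bu^{k-1}\phi_j(uh_j)\diff u.
\end{equation}
Moreover, for every $t>0$ and every $j$,
\begin{equation}\label{eq:partial}
\frac{\partial}{\partial h_j}\mu(tK_h)=c_kt^kh_j^{k-1}\phi_j(th_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $C_j$ be the set of $z$ for which $\max_i|\langle z,\theta_i\rangle|/h_i$ is attained at $i=j$. These sets cover $\K^n$. Two of them intersect inside the zero set of a nonzero real quadratic form, so the intersections are null. Write $z=\zeta\theta_j+y$ with $\zeta\in\K$ and $y\in\theta_j^\perp$. By symmetry, the integral of $\varrho\mathbf 1_{C_j}$ over $y$ depends only on $|\zeta|$, and it equals $\phi_j(|\zeta|)$. On $C_j$, the condition $z\in bK_h\setminus aK_h$ means $ah_j<|\zeta|\le bh_j$. Fubini's theorem gives \eqref{eq:cones}.

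In the same coordinates, $\mu(K_h)=c_k\int_0^{h_j}s^{k-1}A(s)\diff s$, where
\[
A(s)=\int_{\theta_j^\perp}\varrho(s\theta_j+y)\prod_{i\ne j}\mathbf 1_{\{|\langle s\theta_j+y,\theta_i\rangle|\le h_i\}}\diff y
\]
does not depend on $h_j$. For $i\neq j$, the functional $y\mapsto\langle y,\theta_i\rangle$ is nonzero on $\theta_j^\perp$. Hence, at any given $s$, the integrand is continuous in $s$ for almost every $y$, and $A$ is continuous by dominated convergence. Since $A(h_j)=\phi_j(h_j)$, we get \eqref{eq:partial} for $t=1$. The general case follows from $tK_h=K_{th}$.
\end{proof}

\section{A crossing condition and the proof of Theorem \ref{thm:main}}\label{sec:cross}

\subsection{The crossing condition}

A \emph{profile} is a continuous function $q$ on $[0,\infty)$ which is positive on $[0,1)$, vanishes on $[1,\infty)$, and is normalized so that
\[
G_q(p)=c_k\int_0^ps^{k-1}q(s)\diff s
\]
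satisfies $G_q(1)=1$.

\begin{definition}
A regular measure $\mu$ satisfies the \emph{crossing condition} with profile $q$ if the following holds. Let $\phi=\phi_{\theta,F}$ be a conical marginal, and let $h,p>0$ and $t>1$ satisfy
\begin{equation}\label{eq:hyp}
tp<1,\qquad\mu\big(\{|\langle z,\theta\rangle|\le h\}\big)\ge G_q(p),\qquad\phi(h)>0,\qquad\frac{\phi(th)}{\phi(h)}=\frac{q(tp)}{q(p)}.
\end{equation}
Then the function
\begin{equation}\label{eq:diff}
u\longmapsto\frac{\phi(uh)}{\phi(h)}-\frac{q(up)}{q(p)}
\end{equation}
is nonnegative on $[1,t]$ and nonpositive on $[t,\infty)$.
\end{definition}

The concavity principle enters through the next proposition.

\begin{proposition}\label{prop:cross}
Let $\beta>0$ and $m=\beta+d$.
\begin{enumerate}
\item[(i)] If $\mu$ is regular with density $\Phi^\beta\mathbf 1_C$, where $\Phi\ge0$ is concave on the convex set $C$, then $\mu$ satisfies the crossing condition with the profile proportional to $(1-s)_+^m$.
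\item[(ii)] The probability measure $\mu_\beta$ with density proportional to $(1-|z|^2)_+^{\beta/2}$ satisfies the crossing condition with the profile $q$ proportional to $(1-s^2)_+^{m/2}$. Moreover, $G_q(p)=\mu_\beta(P_p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume \eqref{eq:hyp}. Then $\phi(th)>0$, so by \eqref{eq:vanish} the set $I=\{u\ge1:\phi(uh)>0\}$ is an interval containing $[1,t]$. For $u\ge1$ outside $I$, the function \eqref{eq:diff} is clearly nonpositive. On $I$ we use that a concave function with two zeros is nonnegative between them and nonpositive elsewhere.

(i) The set $\{(s,y):s>0,\ y\in sF,\ s\theta+y\in C\}$ is convex, and $\Phi(s\theta+y)$ is concave on it. By Theorem~\ref{thm:BBL}, the function
\[
u\longmapsto\Big(\frac{\phi(uh)}{\phi(h)}\Big)^{1/m}-\frac{1-up}{1-p}
\]
is concave on $I$. It vanishes at $u=1$ and $u=t$, and the claim follows.

(ii) Integrating over $z_2,\dots,z_n$ gives $G_q(p)=\mu_\beta(P_p)$. By rotational invariance, the second condition in \eqref{eq:hyp} therefore says that $G_q(h)\ge G_q(p)$. As $p<1$, we get $h\ge p$.

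For $u\in I$ we have $uh<1$. Put $x(u)=\sqrt{u^{-2}-h^2}$, a strictly decreasing function of $u$. By scaling, there is a constant $c>0$ such that
\[
\phi(uh)=c\,u^m\psi\big(x(u)\big),\qquad\text{where}\qquad\psi(x)=\int_{hF}(x^2-|y|^2)_+^{\beta/2}\diff y.
\]
The function $\sqrt{x^2-|y|^2}$ is concave on the convex set $\{(x,y):y\in hF,\ |y|<x\}$. So $\psi^{1/m}$ is concave on $x(I)$, by Theorem~\ref{thm:BBL}. Also, $1-u^2p^2=u^2(x(u)^2+h^2-p^2)$. Hence, with $x=x(u)$,
\[
\frac1u\bigg[\Big(\frac{\phi(uh)}{\phi(h)}\Big)^{1/m}-\Big(\frac{q(up)}{q(p)}\Big)^{1/m}\bigg]
=\Big(\frac{\psi(x)}{\psi(x(1))}\Big)^{1/m}-\sqrt{\frac{x^2+h^2-p^2}{1-p^2}}.
\]
Because $h\ge p$, the square root is a convex function of $x$. The right-hand side is thus concave in $x$. It vanishes at $x(1)$ and $x(t)$, which proves the claim.
\end{proof}

\subsection{From crossing to domination}

\begin{theorem}\label{thm:general}
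A regular measure which satisfies the crossing condition with profile $q$ dominates $G_q$.
\end{theorem}

\begin{proof}
Fix $t>1$ and write $G=G_q$. The restriction of $G$ to $[0,1]$ is an increasing bijection of $[0,1]$, and we set $\Lambda(v)=G(tG^{-1}(v))$. The function $\Lambda$ is continuous and nondecreasing, and $\Lambda(G(p))=G(tp)$ for all $p\ge0$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\mu(tK)\ge\Lambda\big(\mu(K)\big)
\end{equation}
for every nonempty symmetric convex set $K$.

\medskip\noindent\textbf{Step 1.} \emph{Reduction to an extremal polyhedron.}
We may assume that $K$ is closed and $K\neq\K^n$. Then $K$ is a countable intersection of sets $\{|\langle z,\theta\rangle|\le h\}$. By monotone convergence, it suffices to treat finite intersections. After discarding redundant constraints, these are the sets $K_h$ of Section~\ref{sec:formula}. Fix $\theta_1,\dots,\theta_M$ and consider the continuous function
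\[
\mathcal D(h)=\mu(tK_h)-\Lambda\big(\mu(K_h)\big),\qquad h\in[0,\infty)^M.
\]
If $\mu$ is supported in $RB$, then $\mathcal D$ does not change when each $h_j$ is replaced by $\min\{h_j,R\}$. So $\mathcal D$ attains its minimum over $[0,\infty)^M$ at some point $h$. Suppose that $\mathcal D(h)<0$, and write $K=K_h$. Since $\Lambda(0)=0$ and $\Lambda\le1$, we have $0<\mu(K)\le\mu(tK)<1$. In particular, all $h_j$ are positive. With $p=G^{-1}(\mu(K))\in(0,1)$, our assumption reads
\begin{equation}\label{eq:contra}
\mu(K)=G(p)\qquad\text{and}\qquad\mu(tK)<G(tp).
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The first-order conditions.}
The function $\Lambda$ is differentiable at $G(p)$, with derivative $t^kq(tp)/q(p)$. All partial derivatives of $\mathcal D$ vanish at $h$, so \eqref{eq:partial} gives
\begin{equation}\label{eq:first}
\forall\ j\in\{1,\dots,M\},\qquad\phi_j(th_j)=\frac{q(tp)}{q(p)}\,\phi_j(h_j).
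\end{equation}
If $tp\ge1$, then $\phi_j(th_j)=0$ for every $j$. By \eqref{eq:vanish} and \eqref{eq:cones}, this forces $\mu(tK)=1$, which is false. Hence $tp<1$.

\medskip\noindent\textbf{Step 3.} \emph{Summation over the facets.}
We claim that for every $j$,
\begin{equation}\label{eq:compare}
\phi_j(uh_j)-\frac{q(up)}{q(p)}\,\phi_j(h_j)\quad\text{is nonnegative for }u\in[1,t]\text{ and nonpositive for }u\ge t.
\end{equation}
If $\phi_j(h_j)=0$, this follows from \eqref{eq:vanish}. Otherwise it follows from the crossing condition. Indeed, \eqref{eq:hyp} holds by Step 2 and because $K\subseteq\{|\langle z,\theta_j\rangle|\le h_j\}$. Now put
\[
\sigma=\frac1{p^kq(p)}\sum_{j=1}^Mh_j^k\phi_j(h_j).
\]
We insert \eqref{eq:compare} into \eqref{eq:cones} and use $G(bp)-G(ap)=c_kp^k\int_a^bu^{k-1}q(up)\diff u$. The intervals $[1,t]$ and $[t,\infty)$ give, respectively,
\[
\mu(tK)-\mu(K)\ge\sigma\big(G(tp)-G(p)\big)\qquad\text{and}\qquad1-\mu(tK)\le\sigma\big(1-G(tp)\big).
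\]
In view of \eqref{eq:contra}, the first inequality implies $\sigma<1$ and the second implies $\sigma>1$. This contradiction proves \eqref{eq:goal}.
\end{proof}

The regularity assumption will be removed with the following lemma.

\begin{lemma}\label{lem:limit}
Suppose that $\mu_i\to\mu$ in total variation and $G_i\to G$ pointwise, where $G$ is continuous and is strictly increasing on $\{p\geq0:G(p)<1\}$. If each $\mu_i$ dominates $G_i$, then $\mu$ dominates $G$.
\end{lemma}

\begin{proof}
Let $\mu(K)\ge G(p)$ and $t\ge1$. If $G(p)=1$, then $\mu(tK)=1$ and there is nothing to prove. Otherwise, for $0<p'<p$ we have $G(p')<\mu(K)$, and so $G_i(p')\le\mu_i(K)$ for large $i$. This gives $\mu(tK)\ge G(tp')$. Let $p'\to p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition~\ref{prop:cross}(ii) and Theorem~\ref{thm:general}, the measure $\mu_\beta$ dominates $p\mapsto\mu_\beta(P_p)$. Letting $\beta\to0$, Lemma~\ref{lem:limit} gives the same for the uniform measure on $B$. After rescaling, this says that every symmetric convex set $K$ satisfies
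\begin{equation}\label{eq:ball}
|K\cap B|\ge|P_p\cap B|\quad\Longrightarrow\quad|K\cap rB|\ge|P_p\cap rB|\ \text{ for all }r\in(0,1].
\end{equation}
This is trivially true for $p=0$ as well.

\begin{lemma}\label{lem:sphere}
Let $K$ be a closed symmetric convex set and let $p,R>0$. If $|K\cap RB|\le|P_p\cap RB|$, then $\cH(K\cap RS)\le\cH(P_p\cap RS)$. If the first inequality is strict, so is the second.
\end{lemma}

\begin{proof}
We may take $R=1$. Choose $p'\in[0,\min\{p,1\}]$ with $|K\cap B|=|P_{p'}\cap B|$. For $r\in(0,1)$,
\[
\frac{1-r^N}N\,\cH(K\cap S)\le|K\cap(B\setminus rB)|\le|P_{p'}\cap(B\setminus rB)|\le\frac{1-r^N}N\,\cH(P_{p'/r}\cap S).
\]
The first inequality holds because $K$ is star-shaped, and the second is \eqref{eq:ball}. The third holds because $z/|z|\in P_{p'/r}$ whenever $z\in P_{p'}$ and $|z|>r$. Letting $r\to1$, we get $\cH(K\cap S)\le\cH(P_{p'}\cap S)$. Since $n\ge2$, the function $s\mapsto\cH(P_s\cap S)$ is strictly increasing on $[0,1]$. If $|K\cap B|<|P_p\cap B|$, then $p'<\min\{p,1\}$, and both assertions follow.
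\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hull}]
Let $K\subseteq B$ be the closed convex hull of $A$. If $|K|<|P_p\cap B|$, then Lemma~\ref{lem:sphere} gives $\cH(A)\le\cH(K\cap S)<\cH(P_p\cap S)$, contrary to the assumption. The identity $\mathrm{conv}(P_p\cap S)=P_p\cap B$ holds because each point of $P_p\cap B$ lies on a chord of $S$ along which $z_1$ is constant.
\end{proof}

To pass to general weights, we use a standard consequence of the layer cake formula. If $\chi$ is integrable on $(0,R)$, where $R\le\infty$, and $g\ge0$ is bounded and nonincreasing, then
\begin{equation}\label{eq:layer}
\int_0^r\chi\ge0\ \text{ for all }r\le R\quad\Longrightarrow\quad\int_0^Rg\chi\ge0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $K$ is closed. Set $f=e^{-w}$ and
\[
\chi(r)=\cH(K\cap rS)-\cH(P_p\cap rS),\qquad D(r)=\int_0^r\chi=|K\cap rB|-|P_p\cap rB|.
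\]
Let $r_*=\inf\{r:D(r)<0\}\in[0,\infty]$. By Lemma~\ref{lem:sphere}, $\chi(r)\le0$ whenever $D(r)\le0$. So once $D$ is negative, it is nonincreasing from then on. It follows that $D\ge0$ up to $r_*$ and $\chi\le0$ on $(r_*,\infty)$.

The function $f\chi$ is integrable, and $\int_0^\infty f\chi=\mu(K)-\mu(P_p)\ge0$. We claim that
\begin{equation}\label{eq:partialint}
\forall\ r>0,\qquad\int_0^rf\chi\ge0.
\end{equation}
For $r\le r_*$, this is \eqref{eq:layer}, since $f$ is nonincreasing. For $r>r_*$, we have $\int_0^rf\chi\ge\int_0^\infty f\chi\ge0$.

Fix $t\ge1$. Put $g(r)=f(tr)/f(r)$ when $f(r)>0$ and $g(r)=0$ otherwise. By \eqref{eq:w}, the function $g$ is nonincreasing on $(0,\infty)$ and takes values in $[0,1]$. Therefore, by \eqref{eq:partialint} and \eqref{eq:layer},
\[
\mu(tK)-\mu(tP_p)=t^N\int_0^\infty f(tr)\chi(r)\diff r=t^N\int_0^\infty gf\chi\ge0.\qedhere
\]
\end{proof}

\section{Log-concave measures, moments and Minkowski sums}\label{sec:beta}

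\begin{proof}[Proof of Theorem \ref{thm:beta}]
The set $C$ has nonempty interior. It is also bounded, because a nonnegative concave function is constant along any line in its domain, while $\Phi^\beta$ is integrable. For $\varepsilon>0$, define
\[
\Phi_\varepsilon(z)=\min\big\{\Phi(z),(1-\|z\|_C)/\varepsilon\big\}
\]
on the interior of $C$, where $\|\cdot\|_C$ is the gauge of $C$, and set $\Phi_\varepsilon=0$ elsewhere. This function is continuous on $\K^n$, symmetric, and concave on $C$. Hence the probability measure with density proportional to $\Phi_\varepsilon^\beta$ is regular, and Proposition~\ref{prop:cross}(i) and Theorem~\ref{thm:general} apply to it. Lemma~\ref{lem:limit} gives the first assertion as $\varepsilon\to0$.

A symmetric log-concave density is proportional to $e^{-V}$, where $V$ is symmetric, convex and nonnegative, with $V(0)=0$. As $\beta\to\infty$, the probability measures with densities proportional to $(1-V/\beta)_+^\beta$ converge to $\mu$ in total variation. Each of them dominates the distribution function $G_\beta$ from the first assertion, and so also $p\mapsto G_\beta(p/\beta)$. These functions converge to $p\mapsto\int_0^ps^{k-1}e^{-s}\diff s$. We conclude by Lemma~\ref{lem:limit}.
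\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:app}]
(i) We repeat the argument of Szarek presented in \cite{LO99}. We may assume that $0<\E\|X\|^a<\infty$, and rescale the seminorm so that $\E\|X\|^a=\E\xi^a$. Then
\[
T(s)=\mathbb P(\|X\|>s)-\mathbb P(\xi>s)
\]
satisfies $\int_0^\infty s^{a-1}T(s)\diff s=0$. By domination, $T(s)\le0$ implies $T\le0$ on $[s,\infty)$. So there is $s_0\in[0,\infty)$ with $T\ge0$ on $(0,s_0)$ and $T\le0$ on $(s_0,\infty)$. Thus
\[
\E\|X\|^b-\E\xi^b=b\int_0^\infty\big(s^{b-a}-s_0^{b-a}\big)s^{a-1}T(s)\diff s\le0.
\]

(ii) Assume that $p_1\le p_2$. By domination, $K'=(p_2/p_1)K$ satisfies $\mu(K')\ge G(p_2)$. By \eqref{eq:quasi}, the set
\[
\frac{p_1}{p_1+p_2}K'+\frac{p_2}{p_1+p_2}L=\frac{p_2}{p_1+p_2}(K+L)
\]
also has measure at least $G(p_2)$. Apply domination once more, with $t=(p_1+p_2)/p_2$.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

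The theorem follows from a quantitative form of the Gaussian B-inequality.

\begin{proposition}\label{prop:deficit}
Let $K\subset\R^n$ be a symmetric convex body with smooth boundary which contains $rB$. Put
\[
a=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\log\gamma_n(e^sK),\qquad b=-\frac{\mathrm d^2}{\mathrm ds^2}\Big|_{s=0}\log\gamma_n(e^sK),\qquad\ell=\log\frac1{\gamma_n(K)}.
\]
Then $a,b\ge0$ and
\begin{equation}\label{eq:deficit}
r\le\sqrt{\frac b2}+\sqrt{\frac{2(a+b)}\ell}.
\end{equation}
\end{proposition}

\begin{proof}
Clearly $a\ge0$. Differentiating $\int_Ke^{ns-e^{2s}|x|^2/2}\diff x$ gives
\[
a=n-\E_K|x|^2\qquad\text{and}\qquad b=2\E_K|x|^2-\mathrm{Var}_K(|x|^2).
\]
Let $u$ solve $\mathcal Lu=|x|^2-\E_K|x|^2$ with $\partial_\nu u=0$. By uniqueness, $u$ is even. The function $v=u+|x|^2/2$ solves the geometric Neumann problem
\begin{equation}\label{eq:v}
\mathcal Lv=a\ \text{ in }K,\qquad\partial_\nu v=\langle x,\nu\rangle\ge r\ \text{ on }\partial K.
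\end{equation}
Integration by parts gives $\mathrm{Var}_K(|x|^2)=\E_K(\mathcal Lu)^2=-2\E_K\langle x,\nabla u\rangle$. Hence, by \eqref{eq:reilly},
\begin{equation}\label{eq:b}
\begin{split}
b&=2\E_K|x|^2+4\E_K\langle x,\nabla u\rangle+\E_K(\mathcal Lu)^2\\
&\ge2\E_K|\nabla v|^2+\E_K\big(\|\nabla^2u\|_\HS^2-|\nabla u|^2\big).
\end{split}
\end{equation}
We use \eqref{eq:b} in two ways. First, the functions $\partial_iu$ are odd, so the last expectation is nonnegative by the Poincar\'e inequality, as in \cite{CFM04}. Thus
\begin{equation}\label{eq:grad}
\E_K|\nabla v|^2\le b/2,
\end{equation}
and in particular $b\ge0$. Secondly, as in \cite{EM21} and \cite[Section~4.1]{CE25}, we have the pointwise identity
\[
\|\nabla^2u\|_\HS^2-|\nabla u|^2=\|\nabla^2v\|_\HS^2-|\nabla v|^2-2\mathcal Lv+n-|x|^2.
\]
By \eqref{eq:v} and \eqref{eq:b}, it gives $b\ge\E_K(\|\nabla^2v\|_\HS^2+|\nabla v|^2)-a$. Therefore
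\begin{equation}\label{eq:hess}
\E_K\|\nabla^2v\|_\HS^2\le a+b.
\end{equation}

Now let $g=(r-|\nabla v|)_+$. By the boundary condition in \eqref{eq:v}, this Lipschitz function vanishes on $\partial K$, and we extend it by zero. Since $g$ is supported in $K$, Jensen's inequality gives $\mathrm{Ent}_{\gamma_n}(g^2)\ge\ell\int g^2\diff\gamma_n$. Moreover, $|\nabla g|\le\|\nabla^2v\|_\HS$ almost everywhere in $K$. The logarithmic Sobolev inequality and \eqref{eq:hess} now yield
\[
\E_Kg^2\le2(a+b)/\ell.
\]
Finally, $r\le|\nabla v|+g$ on $K$. Taking $L_2$ norms and using \eqref{eq:grad}, we obtain \eqref{eq:deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Approximating $K$ from inside and slightly decreasing $r$, we may assume that $K$ is a convex body with smooth boundary. Put $\delta=(1-\kappa)/5$, so that $r>4/\delta^3$. Let $a(t)$, $b(t)$, $\ell(t)$ be the quantities of Proposition~\ref{prop:deficit} for the body $tK$. Then $a(t)=t\frac{\mathrm d}{\mathrm dt}\log\gamma_n(tK)$ and $b(t)=-ta'(t)\ge0$, so $a$ is nonincreasing.

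We have $tK+(1-t)rB\subseteq K$ and $\gamma_n(K)\le1/2$. The Gaussian isoperimetric inequality (see \cite{Lat02}) therefore gives $\ell(t)\ge(1-t)^2r^2/2$. We claim that for $t\in[\delta,1-\delta]$,
\begin{equation}\label{eq:alt}
a(t)\le r^2\quad\Longrightarrow\quad b(t)\ge2(1-\delta)^2t^2r^2.
\end{equation}
This is clear if $b(t)>2r^2$. Otherwise $2(a(t)+b(t))/\ell(t)\le12/\delta^2$, and \eqref{eq:deficit} for the body $tK\supseteq trB$ gives
\[
\sqrt{b(t)/2}\ge tr-4/\delta\ge tr-\delta^2r\ge(1-\delta)tr.
\]

Next we show that
\begin{equation}\label{eq:alower}
\forall\ t\in(0,1],\qquad a(t)\ge r^2(\kappa-t^2).
\end{equation}
Let $t\in[\delta,1-\delta]$. If $a(t)\le r^2$, then $a\le r^2$ on all of $[t,1-\delta]$, and \eqref{eq:alt} gives
\[
a(t)\ge\int_t^{1-\delta}\frac{b(\tau)}\tau\diff\tau\ge(1-\delta)^2r^2\big((1-\delta)^2-t^2\big)\ge r^2(1-4\delta-t^2).
\]
The final bound also holds when $a(t)>r^2$, and it implies \eqref{eq:alower} in this range. For $t<\delta$ we have $a(t)\ge a(\delta)\ge r^2(1-5\delta)=\kappa r^2$. For $t>1-\delta$, the right-hand side of \eqref{eq:alower} is negative. This proves \eqref{eq:alower}. Integrating it, we get
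\[
\log\frac{\gamma_n(K)}{\gamma_n(tK)}=\int_t^1\frac{a(\tau)}\tau\diff\tau\ge r^2\Big(\kappa\log\frac1t-\frac{1-t^2}2\Big),
\]
which is \eqref{eq:small}.
\end{proof}

\section{Further remarks and open problems}\label{sec:last}

\subsection{Monotone densities}

The convexity assumption in \eqref{eq:w} cannot be dropped from Theorem~\ref{thm:main}. In $\R^2$, let $K=2B$ and $P=P_{1/2}$, and let $\mu$ have density proportional to $\mathbf 1_B+\varepsilon\mathbf 1_{100B}$. Since $|K\cap B|>|P\cap B|$ and $|K|<|P\cap100B|$, there is $\varepsilon>0$ for which $\mu(K)=\mu(P)$. Both $2K$ and $2P$ contain $B$, while $|2K|=16\pi<|2P\cap100B|$. Hence $\mu(2K)<\mu(2P)$.

\subsection{The uniform measure on the sphere}

Lemma~\ref{lem:sphere} compares the areas of $K\cap RS$ and $P_p\cap RS$ under a hypothesis on volumes. It is natural to ask for a statement that involves areas only.

\begin{question}
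Does the conclusion of Theorem~\ref{thm:main} hold for the uniform measure on $S$?
\end{question}

This corresponds formally to $\beta=-2$ in Proposition~\ref{prop:cross}(ii), where Theorem~\ref{thm:BBL} is not available.

\subsection{Equality cases}

Our reduction to polyhedra does not identify the cases of equality.

\begin{question}
Assume that $s\mapsto w(e^s)$ is finite and strictly convex. If $0<\mu(K)=\mu(P_p)$ and $\mu(tK)=\mu(tP_p)$ for some $t>1$, must the closure of $K$ be the image of $P_p$ under a $\K$-linear isometry?
\end{question}

\end{document}
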